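\documentclass[a4paper]{amsart}

\usepackage{a4wide,amsfonts,amssymb,amsmath}
\usepackage[english]{babel}
\usepackage[all]{xy}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\newtheorem{genass}[lem]{General Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\RM}{\boldsymbol{\mathsf{RM}}}
\newcommand{\vL}{\boldsymbol{\mathsf{L}}^{2}}
\newcommand{\vH}{\boldsymbol{\mathsf{H}}^{1}}
\newcommand{\tL}{\boldsymbol{\mathcal{L}}^{2}_{\bbS}}
\newcommand{\tHc}{\mathring{\boldsymbol{\mathcal{H}}}_{\bbS}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\vu}{\bs{u}}
\newcommand{\vv}{\bs{v}}
\newcommand{\vx}{\bs{x}}
\newcommand{\vo}{\bs{\omega}}
\newcommand{\tS}{\bs{S}}
\newcommand{\tT}{\bs{T}}
\newcommand{\tN}{\bs{N}}
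\newcommand{\tA}{\bs{A}}
\newcommand{\tQ}{\bs{Q}}
\newcommand{\tE}{\bs{E}}
\newcommand{\tSig}{\bs{\Sigma}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bav}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\skw}{skw}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\spn}{spn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Div}{Div}
\def\div{\operatorname{div}}
\newcommand{\symna}{\sym\nabla}

\title[The Elasticity Complex: An Isoperimetric Inequality]
{The Elasticity Complex:\\ An Isoperimetric Inequality for the\\ Fundamental Frequency of a Free Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that among all traction-free elastic bodies in $\R^{3}$ of given volume,
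made of a given homogeneous isotropic material,
the ball has the highest fundamental frequency, and that it is the only maximiser.
This is the Szeg\H{o}--Weinberger inequality for three-dimensional elasticity.
It holds for every Poisson ratio in $(-1,1/2]$, the incompressible case included,
for bounded strong Lipschitz domains of arbitrary topology,
and with a quadratic stability estimate.
In particular, we obtain the sharp lower bound, in terms of the volume,
for the last Friedrichs/Poincar\'e constant of the elasticity complex.
Weinberger's trial fields cannot be made orthogonal to the rigid motions.
We show that the resulting loss is always smaller than the gain due to the deviation from a ball.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Our subject is the last link of the elasticity complex and of its dual,
\begin{equation*}
\xymatrixcolsep{9ex}\xymatrixrowsep{1ex}
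\xymatrix{
\cdots \ar[r] & \tHc(\Div,\Om) \ar[r]^-{\Div} & \vL(\Om) \ar[r]^-{\pi_{\RM}} & \RM,\\
\cdots & \ar[l] \tL(\Om) & \ar[l]_-{-\symna} \vH(\Om) & \ar[l]_-{\iota_{\RM}} \RM,
}
\end{equation*}
on a bounded strong Lipschitz domain $\Om\subset\R^{3}$.
Here $\RM$ is the six-dimensional space of rigid motions, and $\tHc(\Div,\Om)$
consists of the symmetric stress fields with square-integrable divergence and vanishing traction.

Pauly and Zulehner \cite{PZ} proved that the elasticity complex is compact,
see also \cite{AH}, and \cite{PS} for mixed boundary conditions.
Their concluding theorem provides Friedrichs/Poincar\'e type estimates
with three optimal constants $c_{0},c_{1},c_{2}$.
The last one, $c_{2}=c_{2}(\Om)$, is the best constant in both of
\begin{equation}
\label{eq:c2}
\begin{aligned}
\forall\,\vv&\in\vH(\Om)\cap\RM^{\bot}
&\qquad \|\vv\|&\leq c_{2}\|\symna\vv\|,\\
\forall\,\tN&\in\tHc(\Div,\Om)\cap\symna\vH(\Om)
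&\qquad \|\tN\|&\leq c_{2}\|\Div\tN\|,
\end{aligned}
\end{equation}
where norms and orthogonality refer to $L^{2}(\Om)$.
Compactness shows that $c_{2}$ is finite, but it does not tell how $c_{2}$ depends on the shape of $\Om$.

This constant has a mechanical meaning.
For Lam\'e parameters $\mu>0$ and $\lambda>-2\mu/3$ let
\begin{equation}
\label{eq:Lambda}
\Lambda_{\lambda,\mu}(\Om)
:=\min_{0\neq\vv\in\vH(\Om)\cap\RM^{\bot}}
\frac{2\mu\|\symna\vv\|^{2}+\lambda\|\div\vv\|^{2}}{\|\vv\|^{2}}.
\end{equation}
For $\lambda=\infty$, the incompressible case, we minimise over solenoidal fields and omit the second term.
Then $\Lambda_{\lambda,\mu}(\Om)^{1/2}$ is the fundamental angular frequency
of a freely vibrating body of unit density, and $\Lambda_{0,1}(\Om)=2/c_{2}(\Om)^{2}$.

Let $\Om^{*}$ be a ball with the volume of $\Om$, and let $R$ be its radius.
The main result of this paper, Theorem \ref{theo:main}, is the inequality
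\begin{equation}
\label{eq:main}
\Lambda_{\lambda,\mu}(\Om)\leq\Lambda_{\lambda,\mu}(\Om^{*})
\qquad\text{for all}\quad\mu>0,\quad-\tfrac{2}{3}\mu<\lambda\leq\infty,
\end{equation}
with equality only for balls.
For $\lambda\geq0$, i.e., for non-negative Poisson ratios, it reads
$$\Lambda_{\lambda,\mu}(\Om)\leq\frac{\mu k^{2}}{R^{2}},
\qquad\text{and in particular}\qquad
c_{2}(\Om)\geq\frac{\sqrt{2}}{k}\,R,$$
where $k=2.5011\ldots$ is the first positive solution of $kj_{2}'(k)=j_{2}(k)$
and $j_{2}$ is a spherical Bessel function.
We also bound the deficit in \eqref{eq:main} from below by the square of the Fraenkel asymmetry of $\Om$.

The corresponding result for the de Rham complex is classical.
There, the last constant is the Poincar\'e constant, and the theorem of Szeg\H{o} \cite{Sz} and Weinberger \cite{W}
states that the ball maximises the first positive Neumann eigenvalue of the Laplacian.
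Brasco and Pratelli \cite{BP} gave the sharp stability estimate.
On convex domains the Poincar\'e constant also controls the Maxwell constants, see \cite{P}.
Chasman \cite{C} extended Weinberger's theorem to free plates under tension, which is a scalar problem of fourth order.
Courtade and Fathi \cite{CF} studied a weighted version of \eqref{eq:c2} on $\R^{n}$
and showed that the Gaussian weight is optimal under moment constraints.
For vector-valued problems the ball cannot be taken for granted.
With Dirichlet boundary conditions it fails to be extremal
for the Stokes operator in $\R^{3}$, see \cite{HMP},
and for the planar Lam\'e system over a large range of Poisson ratios, see \cite{HLP}.
The free vibrations of the ball itself were computed by Lamb \cite{L} in 1882.
To our knowledge, \eqref{eq:main} has not been proved before.

\begin{rem}[Comparison with Weinberger's proof]
\label{rem:weinberger}
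Weinberger extends the three first eigenfunctions of the ball radially to the whole space.
He makes them orthogonal to the constants on $\Om$ by choosing the origin,
so that three conditions are met by three parameters.
Then he adds the three inequalities and compares integrals of radial functions.
We use his radial extension, his summation, and his comparison.
His choice of the origin is sufficient only for markedly negative Poisson ratios, see Section \ref{ssec:radial}.

For all other materials the fundamental mode of the ball is torsional, of angular degree two, and has multiplicity five.
Orthogonality to $\RM$ then amounts to thirty conditions.
They involve moments of $\Om$ of degree two and three, which no choice of the origin can remove.
The loss caused by these moments is of the same order as the gain in Weinberger's comparison.
Our proof shows that the gain prevails for every domain, and it rests on three observations.
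\begin{itemize}
\item[\bf(i)]
A domain whose frequency is not clearly below that of the ball has tightly restricted second moments.
\item[\bf(ii)]
The moment of degree three, which couples the torsional fields to the rotations,
couples them even more strongly to the linear strain fields, and with a favourable sign.
Adding suitable linear fields removes this loss to leading order.
\item[\bf(iii)]
The moment of degree two, which couples the torsional fields to the translations,
is controlled by a bathtub argument whose constant is small enough in the range left open by (i).
\end{itemize}
\end{rem}

Section \ref{sec:not} fixes the notation and collects elementary facts about moments and Bessel functions.
In Section \ref{sec:ball} we identify the fundamental mode of the ball for all materials and study its radial profile.
Section \ref{sec:general} treats general domains and contains the main results.
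The algebraic identities we need are proved in Appendix \ref{app:formulas}.
All numerical inequalities in the proofs can be checked by hand.

\section{Notations and Preliminaries}
\label{sec:not}

Vectors and matrices are printed in boldface.
We write $\sym$, $\skw$, $\dev$ for the symmetric, skew-symmetric, and trace-free part of a matrix,
$\tA:\tT=\tr(\tA^{\top}\tT)$, $|\tA|^{2}=\tA:\tA$, $\bs{a}\otimes\bs{b}=\bs{a}\bs{b}^{\top}$,
and $(\spn\bs{a})\bs{b}=\bs{a}\times\bs{b}$.
We fix an orthonormal basis $\tS_{1},\dots,\tS_{5}$ of the space $\bbS_{0}$
of symmetric trace-free $3\times3$ matrices.
Polar coordinates are $r=|\vx|$ and $\vo=\vx/r$.
The open unit ball is $B$, the Legendre polynomials are $P_{\ell}$, and $t_{+}=\max\{t,0\}$.

\subsection{Domains and Eigenvalues}

By Korn's inequality and Rellich's selection theorem the minimum in \eqref{eq:Lambda} exists.
It is the first positive eigenvalue of the Lam\'e operator (the Stokes operator if $\lambda=\infty$)
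with traction-free boundary.
Since $\Lambda_{\lambda,\mu}(t\Om)=\mu t^{-2}\Lambda_{\lambda/\mu,1}(\Om)$,
we may normalise as follows until Section \ref{ssec:mainres}.

\begin{genass}
$\Om\subset\R^{3}$ is a bounded strong Lipschitz domain with $|\Om|=|B|$, and $\mu=1$.
\end{genass}

We abbreviate $\Lambda_{\lambda}:=\Lambda_{\lambda,1}$. This quantity is non-decreasing in $\lambda\in(-2/3,\infty]$.
As rigid motions are solenoidal and strain-free,
\begin{equation}
\label{eq:rayleigh}
2\|\symna\vv\|^{2}\geq\Lambda_{\infty}(\Om)\min_{\bs{r}\in\RM}\|\vv-\bs{r}\|^{2}
\qquad\text{for all }\vv\in\vH(\Om)\text{ with }\div\vv=0.
\end{equation}
The Fraenkel asymmetry is
$$\cA=\cA(\Om):=\min_{\bs{y}\in\R^{3}}\frac{|\Om\,\triangle\,(\bs{y}+\Om^{*})|}{|\Om|}\in[0,2].$$
For a strong Lipschitz domain it vanishes if and only if $\Om$ is a ball.

\subsection{Averages and Moments}

Functions of $r$ are identified with radial functions on $\R^{3}$. We put
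$$\av{\varphi}:=\frac{1}{|B|}\int_{\Om}\varphi\,d\vx,\qquad
[\varphi]:=\frac{1}{|B|}\int_{\Om\triangle B}\varphi\,d\vx.$$
For a radial function $\rho$ and $\ell\geq1$ the moment $M_{\ell}(\rho)\geq0$ is defined by
$$M_{\ell}(\rho)^{2}:=\frac{1}{|B|^{2}}\int_{\Om}\int_{\Om}\rho(r)\rho(r')P_{\ell}(\vo\cdot\vo')\,d\vx\,d\vx'.$$
By the addition theorem, $M_{\ell}(\rho)=|\av{\rho\,\bs{y}_{\ell}(\vo)}|$,
where $\bs{y}_{\ell}$ is a vector of $2\ell+1$ spherical harmonics of degree $\ell$ with $|\bs{y}_{\ell}|=1$.
So $M_{\ell}$ is a seminorm. In particular,
$$M_{1}(\rho)=|\av{\rho\,\vo}|,\qquad
M_{2}(\rho)=\sqrt{3/2}\,|\dev\av{\rho\,\vo\otimes\vo}|.$$

\begin{lem}[Comparison with the ball]
\label{lem:compare}
Let $G$ and $\rho$ be locally bounded radial functions.
\begin{itemize}
\item[\bf(i)]
If $G\geq G(1)$ on $(0,1)$ and $G\leq G(1)$ on $(1,\infty)$, then
$\av{G}=|B|^{-1}\int_{B}G-[\,|G-G(1)|\,]$. In particular,
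$$X:=\av{r^{2}}-\tfrac{3}{5}=[\,|1-r^{2}|\,]\geq0.$$
\item[\bf(ii)]
$M_{\ell}(\rho)\leq[\,|\rho|\,]$ for $\ell\geq1$.
\item[\bf(iii)]
If $\rho\geq c\,(1-r)_{+}$ with $c>0$, then $[\rho]\geq c\,\cA^{2}/24$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\int_{\Om}-\int_{B}=\int_{\Om\setminus B}-\int_{B\setminus\Om}$.
This functional annihilates the constants, which gives (i).
Since $\int_{B}\rho\,\bs{y}_{\ell}=0$, it also gives (ii).
For (iii) let $s:=|B\setminus\Om|/|B|\geq\cA/2$.
With $1-r\geq(1-r^{3})/3$ we get $[\rho]\geq c\int_{0}^{s}(v/3)\,dv=cs^{2}/6$.
\end{proof}

\subsection{Bessel Functions}

Let $j_{\ell}$, $\ell\geq0$, be the spherical Bessel functions. They are positive on $(0,\pi)$.
For $0<z<\pi^{2}$ we set
$$b_{\ell}(z):=\frac{\sqrt{z}\,j_{\ell+1}(\sqrt{z})}{j_{\ell}(\sqrt{z})}
=\sum_{n\geq1}\frac{2z}{x_{\ell,n}^{2}-z},$$
where the $x_{\ell,n}\geq\pi$ are the positive zeros of $j_{\ell}$, see \cite[\S15.41]{Wat}.
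Hence $b_{\ell}(z)/z$ is positive and strictly increasing.
The usual recurrence relations take the form
\begin{equation}
\label{eq:rec}
\frac{xj_{\ell}'(x)}{j_{\ell}(x)}=\ell-b_{\ell}(x^{2}),\qquad
b_{\ell}(z)=\frac{z}{2\ell+3-b_{\ell+1}(z)}.
\end{equation}
Since $j_{0}(\pi)=0$, the function $b_{1}$ maps $(0,\pi^{2})$ onto $(0,3)$.

\begin{lem}[Bessel quotients]
\label{lem:bessel}
The following assertions hold.
\begin{itemize}
\item[\bf(i)]
For $0<z\leq6.3$ we have $b_{\ell}(z)\leq z/(2\ell+2)$ if $\ell\geq2$, and so $b_{\ell}(z)<1$ if $\ell\geq3$.
\item[\bf(ii)]
The equation $b_{2}(z)=1$ has exactly one solution $z=k^{2}$ in $(0,\pi^{2})$, and $6.253<k^{2}<6.3$.
\end{itemize}
\end{lem}

\begin{proof}
For fixed $z$ we have $b_{\ell}(z)\to0$ as $\ell\to\infty$.
If $b_{\ell+1}(z)\leq1$, then $b_{\ell}(z)\leq z/(2\ell+2)$ by \eqref{eq:rec}.
Backward induction gives (i).

By \eqref{eq:rec}, $b_{2}(z)-1$ has the sign of $z+b_{3}(z)-7$.
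At $z=6.3$ this is positive, because $b_{3}(z)>z/9$.
At $z=6.253$, (i) and \eqref{eq:rec} give successively $b_{5}<0.522$, $b_{4}<0.597$, $b_{3}<0.745$,
so the sign is negative. As $b_{2}$ is strictly increasing, (ii) follows.
\end{proof}

\section{The Ball}
\label{sec:ball}

\subsection{The Fundamental Mode}

The frequency equations below are due to Lamb \cite{L}.
We need to know which of their roots is the smallest, for all $\lambda$, and we include a proof.
For $-2/3<\lambda<\infty$ let
$$\eta:=\frac{1}{\lambda+2}\in(0,\tfrac{3}{4}),$$
and let $z_{0}=z_{0}(\lambda)\in(0,\pi^{2}/\eta)$ be the solution of $b_{1}(\eta z_{0})=3-4\eta$.

\begin{theo}[Fundamental frequency of the ball]
\label{theo:ball}
For $-2/3<\lambda<\infty$ we have $\Lambda_{\lambda}(B)=\min\{k^{2},z_{0}\}$.
For $0\leq\lambda\leq\infty$ we have $\Lambda_{\lambda}(B)=k^{2}$.
\end{theo}

\begin{proof}
Let $\lambda<\infty$. Every eigenspace with eigenvalue $z>0$ is spanned by separated fields,
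see \cite{L} or \cite[Chapter XII]{Love}.
These are the toroidal fields $\psi\,\vo\times\nabla_{\vo}Y$ with $\ell\geq1$,
and the spheroidal fields, which are linear combinations of
$$\nabla(\phi Y),\qquad
\rot\rot(\psi Y\vx)=\ell(\ell+1)\frac{\psi}{r}\,Y\vo+\frac{(r\psi)'}{r}\,\nabla_{\vo}Y.$$
Here $Y$ is a spherical harmonic of degree $\ell\geq0$, and $\phi$, $\psi$
are multiples of $j_{\ell}(\sqrt{\eta z}\,r)$, $j_{\ell}(\sqrt{z}\,r)$, respectively.
Where these do not vanish at $r=1$, we normalise $\phi(1)=\psi(1)=1$ and put
$\alpha:=b_{\ell}(\eta z)$, $\beta:=b_{\ell}(z)$.

A toroidal field is traction-free if and only if $\psi'(1)=\psi(1)$, i.e., $\beta=\ell-1$.
By Lemma \ref{lem:bessel} the only solution with $0<z\leq k^{2}$ is $z=k^{2}$, $\ell=2$.

By Bessel's equation and \eqref{eq:rec}, half the tractions of the two spheroidal fields,
written in the basis $Y\vo$, $\nabla_{\vo}Y$, are the columns of
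$$\begin{bmatrix}
\ell(\ell-1)+2\alpha-z/2&\ell(\ell+1)(\ell-1-\beta)\\
\ell-1-\alpha&\ell^{2}-1+\beta-z/2
\end{bmatrix}.$$
For $\ell=0$ only the upper left entry is present.
It vanishes if and only if $b_{1}(\eta z)=3-4\eta$.
So $z_{0}$ is the smallest positive eigenvalue with $\ell=0$.
For $\ell\geq1$ the determinant is
$$\Delta_{\ell}=(\ell-1)(\ell+2)\big((\ell+1)\alpha+\ell\beta-\alpha\beta\big)
-\frac{z}{2}\big((\ell-1)(2\ell+1)+2\alpha+\beta\big)+\frac{z^{2}}{4}.$$
We show that $\Delta_{\ell}\neq0$ for $0<z\leq\min\{k^{2},z_{0}\}$.
In this range $z<6.3$, and since $b_{1}(y)\geq y/5$,
\begin{equation}
\label{eq:eta}
b_{1}(\eta z)+4\eta\leq3,\qquad
\eta\leq\frac{15}{20+z}\leq\bar\eta:=\frac{3}{4}-\frac{z}{36}.
\end{equation}

$\bullet$ Let $\ell=1$ and suppose that $\Delta_{1}=0$, i.e., $2\alpha+\beta=z/2$.
Put $\gamma:=b_{2}(z)\in(0,1]$ and $u:=\alpha/z$.
As $\beta=z/(5-\gamma)$, we have $u=(3-\gamma)/(20-4\gamma)$.
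The monotonicity of $b_{2}(y)/y$ gives $z\geq k^{2}\gamma$ and $b_{2}(\eta z)\leq\eta\gamma$.
Hence $\eta=u(5-b_{2}(\eta z))\geq u(5-\eta\gamma)$, and \eqref{eq:eta} yields
$$3\geq zu+4\eta\geq\frac{25}{4}\gamma u+\frac{20u}{1+\gamma u}.$$
After inserting $u$ and clearing denominators, this becomes
$140-63\gamma-98\gamma^{2}+25\gamma^{3}\leq0$.
But this polynomial decreases on $[0,1]$ and equals $4$ at $\gamma=1$.

$\bullet$ Let $\ell=2$. Then $\Delta_{2}=\alpha(12-4\beta-z)+\beta(8-z/2)-5z/2+z^{2}/4$.
For $\alpha,\beta\in[0,1.02]$ this expression increases in $\alpha$ and in $\beta$.
From $b_{3}(y)\leq y/8$ and \eqref{eq:eta} we get
$$\alpha\leq\frac{120z}{1120+41z}\leq1.02,\qquad\beta\leq\frac{8z}{56-z}\leq1.02.$$
Therefore
$$\frac{(1120+41z)(56-z)}{z}\,\Delta_{2}\leq-4480-1116z+352.5z^{2}-10.25z^{3}.$$
The right hand side is convex on $[0,6.3]$, negative at $0$, and less than $-83$ at $6.3$.
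So $\Delta_{2}<0$.

$\bullet$ Let $\ell\geq3$. For $\alpha,\beta\in[0,1]$ the expression $\Delta_{\ell}$ increases in $\alpha$ and in $\beta$.
With $n:=2\ell+3$ we have $\alpha\leq\bar\eta z/(n-z/10)$ and $\beta\leq z/(n-z/10)<1$.
Inserting these bounds and using $\bar\eta\geq1/2$, we find
$$\frac{2\Delta_{\ell}}{z}\leq-\frac{\ell-1}{n}\Big(\frac{\ell(\ell-1)}{2}+d_{\ell}z\Big)
+z\Big(\frac{1}{2}-\frac{2}{n}-\frac{(\ell-1)(\ell+2)}{n^{2}}\Big),$$
where $d_{\ell}:=(\ell+1)(\ell+2)/18-(2\ell+1)/10>0$.
For $\ell=3$ the right hand side is at most $-2/3+0.07z$.
For $\ell\geq4$ it is at most $-18/11+z/4$. Both are negative.

This proves the first assertion.
For $\lambda=0$ we have $b_{1}(k^{2}/2)\leq3.15/4<1=3-4\eta$, so $z_{0}>k^{2}$ and $\Lambda_{0}(B)=k^{2}$.
The toroidal eigenfields are solenoidal, so $\Lambda_{\infty}(B)\leq k^{2}$.
Monotonicity in $\lambda$ gives the second assertion.
\end{proof}

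\begin{rem}[The two regimes]
Numerically, $z_{0}=k^{2}$ at the Poisson ratio $\lambda/(2\lambda+2)\approx-0.125$.
Above this value the fundamental mode is torsional, and below it the mode is radial.
We shall not use this value.
\end{rem}

\subsection{The Torsional Profile}
\label{ssec:profile}

We continue the torsional eigenfields to $\R^{3}$ by
\begin{equation}
\label{eq:trial}
\vu_{j}:=f(r)\,\vo\times\tS_{j}\vo,\qquad
f(r):=\begin{cases}j_{2}(kr)/j_{2}(k),&r\leq1,\\ r,&r\geq1,\end{cases}
\qquad g(r):=\frac{f(r)}{r}.
\end{equation}
Since $b_{2}(k^{2})=1$, we have $f'(1)=1$, and the $\vu_{j}$ are of class $C^{1}$.
By Lemma \ref{lem:formulas} they are solenoidal, $\sum_{j}|\vu_{j}|^{2}=f^{2}$, and
\begin{equation}
\label{eq:F}
\sum_{j=1}^{5}\big(2|\symna\vu_{j}|^{2}-k^{2}|\vu_{j}|^{2}\big)
=(f'-g)^{2}+(4-k^{2}r^{2})g^{2}=:F(r).
\end{equation}
The gain in Weinberger's comparison is measured by $w$, and two error terms by $e_{1}$ and $e_{3}$, where
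$$w:=\frac{|F-F(1)|}{k^{2}},\qquad e_{1}:=r(f-1),\qquad e_{3}:=rf+f'-2g.$$
For $r\geq1$ we have $F=4-k^{2}r^{2}$, $w=e_{3}=r^{2}-1$, and $e_{1}=r(r-1)$.

\begin{lem}[Profile estimates]
\label{lem:profile}
For $0<r<1$ and $q:=1-r^{2}$ the following estimates hold.
\begin{itemize}
\item[\bf(i)]
$r^{2}\leq r^{2}(3-r^{2})/2\leq f\leq r$.
\item[\bf(ii)]
$e_{1}^{2}\leq\frac{8}{27}q^{2}$ and $0\leq e_{3}\leq\frac{1}{2}q$.
\item[\bf(iii)]
$F\geq F(1)$ and $w\geq0.36\,(1-g^{2})+qg^{2}$.
\end{itemize}
Moreover, $\av{F}=-k^{2}[w]$.
\end{lem}

\begin{proof}
By \eqref{eq:rec}, $rf'/f=2-b_{2}(k^{2}r^{2})\geq1$. So $g$ increases, and $f\leq r$. Let
$$p:=2g-f'=g\,b_{2}(k^{2}r^{2})=\frac{k\,j_{3}(kr)}{j_{2}(k)},\qquad p(1)=1.$$
The function $x^{-3}j_{3}(x)$ has the derivative $-x^{-3}j_{4}(x)$ and thus decreases on $(0,\pi)$.
Together with $b_{2}(k^{2}r^{2})\leq r^{2}$ this gives $r^{3}\leq p\leq rf$.
Integrating $(f/r^{2})'=-p/r^{2}\leq-r$ from $r$ to $1$ completes (i).

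Next, $0\leq e_{3}=rf-p\leq r^{2}(1-r)\leq q/2$.
By (i), $|e_{1}|\leq r(2-r^{2})q/2$, and the maximum of $r^{2}(2-r^{2})^{2}/4$ on $[0,1]$ is $8/27$.
This is (ii).

Dropping the first square in \eqref{eq:F} and using $F(1)=4-k^{2}$, we get
$$F-F(1)\geq(k^{2}-4)(1-g^{2})+k^{2}qg^{2}.$$
As $k^{2}>25/4$, (iii) follows.

Finally, Bessel's equation gives $r^{2}F=\big(r^{2}f(f'-g)\big)'$ on $(0,1)$, so $\int_{B}F=0$.
Now apply Lemma \ref{lem:compare} (i).
\end{proof}

The rotations will use up a part of $w$. What remains is the weight
\begin{equation}
\label{eq:W}
W:=w-\frac{\frac{27}{80}e_{1}^{2}+\frac{5}{96}e_{3}^{2}}{|1-r^{2}|},\qquad r\neq1.
\end{equation}

\begin{lem}[Reduced weight]
\label{lem:W}
With $\theta:=0.82$ we have for all $0<r\neq1$
$$W\geq\theta\,g\,\min\{|1-r^{2}|,\,0.9\,r\},\qquad W\geq\tfrac{1}{5}(1-r)_{+}.$$
\end{lem}

\begin{proof}
$\bullet$ Let $r>1$. Then $g=1$ and
$$W=(r^{2}-1)\,\kappa(r),\qquad\kappa(r):=\frac{91}{96}-\frac{27}{80}\Big(\frac{r}{r+1}\Big)^{2}.$$
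The function $\kappa$ decreases, with $\kappa(1.6)>0.82$, $\kappa(2)>0.79$, and $\kappa>0.61$ everywhere.
This settles $r\leq1.6$.
For $1.6\leq r\leq2$ we get $W/r\geq0.975\cdot0.79$, and for $r\geq2$ we get $W/r\geq1.5\cdot0.61$.
Both numbers exceed $0.9\,\theta=0.738$.

$\bullet$ Let $r<1$. Then $r\leq g\leq1$, and Lemma \ref{lem:profile} gives
$$W\geq0.36\,(1-g^{2})+q\,(g^{2}-0.114).$$
Suppose first that $q\leq0.6$.
The expression $0.36(1-g^{2})+q(g^{2}-0.82g-0.114)$ is affine in $q$ and non-negative at $q=0$.
At $q=0.6$ it equals $0.2916-0.492g+0.24g^{2}$, which is at least $0.0396$ for $g\in[0,1]$.
Hence $W\geq\theta gq\geq(1-r)/2$, where we used $g\geq r>0.63$.

If $q\geq0.6$, then $r<0.64$ and $W\geq0.246+0.24g^{2}$.
Thus $W\geq1/5$ and $W\geq0.48g\geq0.9\,\theta gr$.
\end{proof}

\section{General Domains}
\label{sec:general}

By Theorem \ref{theo:ball} we have to bound $\Lambda_{\lambda}(\Om)$ by $k^{2}$, and for negative $\lambda$ also by $z_{0}$.
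\begin{itemize}
\item
In Sections \ref{ssec:apriori}--\ref{ssec:transl} we prove $\Lambda_{\infty}(\Om)\leq k^{2}$ (Theorem \ref{theo:torsion}).
We first restrict the second moments of $\Om$ (Lemma \ref{lem:apriori}).
Then we estimate the losses due to the rotations (Lemma \ref{lem:rot}) and the translations (Lemma \ref{lem:transl}).
\item
In Section \ref{ssec:radial} we prove $\Lambda_{\lambda}(\Om)\leq z_{0}$ for $\lambda\leq0$ (Theorem \ref{theo:radial}).
Section \ref{ssec:mainres} combines the two bounds.
\end{itemize}

\subsection{Linear Fields: A Priori Bounds}
\label{ssec:apriori}

In this and the next two subsections we choose coordinates with
$$\av{\vx}=0,\qquad
\tSig:=\av{\vx\otimes\vx}=\diag(\sigma_{1},\sigma_{2},\sigma_{3}),\qquad
\sigma_{1}\geq\sigma_{2}\geq\sigma_{3}>0.$$
Then $\tr\tSig=3/5+X$. We put
$$h:=\frac{1}{2}\Big(\frac{1}{\sigma_{2}}+\frac{1}{\sigma_{3}}\Big),\qquad
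m_{1}:=M_{1}(rf),\qquad m_{2}:=M_{2}(f),\qquad m_{3}:=M_{3}(rf).$$
For the ball, $h=5$ and $X=m_{1}=m_{2}=m_{3}=0$.

\begin{lem}[A priori bounds]
\label{lem:apriori}
Let $\Lambda_{\infty}(\Om)\geq25/4$. Then
$$X\leq0.36,\qquad m_{2}\leq0.36,\qquad h\leq\tfrac{65}{8},\qquad hX\leq\tfrac{9}{8}.$$
\end{lem}

\begin{proof}
Let $\tT=\diag(t_{1},t_{2},t_{3})$ be trace-free.
The field $\tT\vx$ is solenoidal and orthogonal to $\RM$. So \eqref{eq:rayleigh} gives
\begin{equation}
\label{eq:linear}
\sum_{i=1}^{3}s_{i}t_{i}^{2}\geq0,\qquad s_{i}:=0.32-\sigma_{i}.
\end{equation}

$\bullet$ On the plane $t_{1}+t_{2}+t_{3}=0$ this quadratic form has the trace $\frac{2}{3}\sum s_{i}$ and the determinant
$$\tfrac{1}{3}(s_{1}s_{2}+s_{1}s_{3}+s_{2}s_{3})
=\tfrac{1}{9}\Big(\big({\textstyle\sum}s_{i}\big)^{2}-\tfrac{3}{2}|\dev\tSig|^{2}\Big).$$
Both are non-negative. Hence $M_{2}(r^{2})\leq\sum s_{i}=0.36-X$, and in particular $X\leq0.36$.
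By Lemma \ref{lem:profile} (i), $f$ lies between $1$ and $r^{2}$ for every $r$.
So Lemma \ref{lem:compare} yields
$$m_{2}\leq M_{2}(r^{2})+[\,|f-r^{2}|\,]\leq(0.36-X)+X=0.36.$$

$\bullet$ The choices $(1,-1,0)$ and $(2,-1,-1)$ in \eqref{eq:linear} give
$\sigma_{1}+\sigma_{2}\leq0.64$ and $\sigma_{1}\leq0.44-X/3$. Consequently,
\begin{equation}
\label{eq:sigma}
\sigma_{2}\geq0.08+\tfrac{2}{3}X,\qquad\sigma_{3}\geq X-0.04.
\end{equation}
Moreover, $\sigma_{1}\sigma_{2}\sigma_{3}\geq1/125$.
To see this, map $\Om$ by a volume-preserving linear map onto a domain
whose matrix $\tSig$ is a multiple of the identity, and apply $X\geq0$ to that domain.
Thus $\sigma_{2}^{2}\geq1/(125\cdot0.44)$, so $\sigma_{2}>0.12$, and
$$2h\leq\frac{1}{\sigma_{2}}+125\,\sigma_{2}(0.64-\sigma_{2})
=\frac{65}{4}-\frac{125(\sigma_{2}-0.26)^{2}(\sigma_{2}-0.12)+0.014}{\sigma_{2}}\leq\frac{65}{4}.$$

$\bullet$ If $X\leq0.12$, it follows that $hX<1$. If $0.12\leq X\leq0.36$, then by \eqref{eq:sigma}
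$$2hX\leq\frac{3X}{0.24+2X}+\frac{X}{X-0.04}
=\frac{9}{4}+\frac{(X-0.12)(X-0.36)}{2(0.24+2X)(X-0.04)}\leq\frac{9}{4},$$
which is the last assertion.
\end{proof}

\subsection{Rotations}
\label{ssec:rot}

The next lemma is the central step. Note that $m_{3}$ does not occur in its conclusion.

\begin{lem}[Elimination of the rotations]
\label{lem:rot}
Let $25/4\leq\Lambda\leq\min\{\Lambda_{\infty}(\Om),k^{2}\}$. Then
$$(k^{2}-\Lambda)\av{f^{2}}\geq k^{2}\big([W]-m_{2}^{2}\big).$$
\end{lem}

\begin{proof}
$\bullet$ \emph{Trial fields.}
Let $\tT_{1},\dots,\tT_{5}\in\bbS_{0}$, to be chosen below, and set
$$\vv_{j}:=\vu_{j}+\tT_{j}\vx,\qquad
\tN_{j}:=\av{\vu_{j}\otimes\vx},\qquad
\tE_{j}:=\av{\symna\vu_{j}}.$$
The $\vv_{j}$ are solenoidal. Since $\av{\vx}=0$,
$$\min_{\bs{r}\in\RM}\bav{|\vv_{j}-\bs{r}|^{2}}
=\bav{|\vu_{j}|^{2}}-|\av{\vu_{j}}|^{2}
+\min_{\tA=-\tA^{\top}}\Big(2\tN_{j}:(\tT_{j}+\tA)+\bav{|(\tT_{j}+\tA)\vx|^{2}}\Big).$$
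For every matrix $\tQ$ the Cauchy--Schwarz inequality gives
$$\bav{|\tQ\vx|^{2}}\geq\sum_{a<b}\big(\sigma_{b}Q_{ab}^{2}+\sigma_{a}Q_{ba}^{2}\big)
\geq\sum_{a<b}\frac{(Q_{ab}-Q_{ba})^{2}}{1/\sigma_{a}+1/\sigma_{b}}
\geq\frac{|\skw\tQ|^{2}}{h}.$$
So the minimum over $\tA$ is at least $2\tN_{j}:\tT_{j}-h|\skw\tN_{j}|^{2}$.
We have $|\skw\tN_{j}|^{2}=\frac{1}{2}|\av{\vx\times\vu_{j}}|^{2}$,
and Lemma \ref{lem:formulas} (i), (ii) show that
$$\sum_{j}|\av{\vu_{j}}|^{2}=m_{2}^{2},\qquad
\sum_{j}|\skw\tN_{j}|^{2}=\tfrac{3}{10}m_{1}^{2}+\tfrac{1}{5}m_{3}^{2}.$$
We apply \eqref{eq:rayleigh} to each $\vv_{j}$ and add up. With \eqref{eq:F} and $\av{F}=-k^{2}[w]$ we obtain
\begin{equation}
\label{eq:sum}
(k^{2}-\Lambda)\av{f^{2}}\geq k^{2}[w]-\Lambda\big(m_{2}^{2}+\tfrac{3}{10}hm_{1}^{2}\big)-Z,
\end{equation}
where
$$Z:=\tfrac{1}{5}\Lambda hm_{3}^{2}+\sum_{j}\big(4\tE_{j}:\tT_{j}-2\Lambda\,\tN_{j}:\tT_{j}+2|\tT_{j}|^{2}\big).$$

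$\bullet$ \emph{Choice of the linear fields.}
Let $\cJ=\cJ(\vo)$ and $\cK=\cK(\vo)$ be the operators on $\bbS_{0}$ defined in Appendix \ref{app:formulas}.
Since $f'-2g=e_{3}-rf$, Lemma \ref{lem:formulas} (iv) gives
$$\sym\tN_{j}=\tfrac{1}{10}\av{rf\cJ}\tS_{j}+\tfrac{1}{5}\av{rf\cK}\tS_{j},\qquad
\tE_{j}=\tfrac{1}{10}\av{(f'+3g)\cJ}\tS_{j}+\tfrac{1}{5}\av{(e_{3}-rf)\cK}\tS_{j}.$$
We choose $\tT_{j}:=\tau\av{rf\cK}\tS_{j}$ with $\tau>0$.
By Lemma \ref{lem:formulas} (iii) the terms with $\cJ$ drop out when we sum over $j$,
and $\av{\rho\,\cK}$ has the Hilbert--Schmidt norm $\sqrt{10}\,M_{3}(\rho)$ for every radial $\rho$.
With $\delta:=[\,|e_{3}|\,]\geq M_{3}(e_{3})$ it follows that
$$\sum_{j}|\tT_{j}|^{2}=10\tau^{2}m_{3}^{2},\qquad
\sum_{j}\tN_{j}:\tT_{j}=2\tau m_{3}^{2},\qquad
\sum_{j}\tE_{j}:\tT_{j}\leq2\tau(\delta m_{3}-m_{3}^{2}).$$
Thus the mass term and the energy term both act in our favour, and
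$$Z\leq\big(\tfrac{1}{5}\Lambda h-4(2+\Lambda)\tau+20\tau^{2}\big)m_{3}^{2}+8\tau\delta m_{3}.$$
Take $\tau:=\Lambda h/(20+10\Lambda)$, and put $y:=m_{3}/(2+\Lambda)$ and $\Theta:=(2+\Lambda)^{2}-\Lambda h$.
As $h\leq65/8$ and $\Lambda\geq25/4$, we have $\Theta\geq17.28$. Therefore
$$Z\leq\frac{\Lambda h}{5}\big(4\delta y-\Theta y^{2}\big)
\leq\frac{4\Lambda h\delta^{2}}{5\Theta}\leq\frac{5}{108}\Lambda h\delta^{2}.$$

$\bullet$ \emph{The error terms.}
Since $\av{r\vo}=0$, we have $m_{1}=M_{1}(e_{1})\leq[\,|e_{1}|\,]$.
The Cauchy--Schwarz inequality and Lemma \ref{lem:compare} (i) give
$[\,|e_{i}|\,]^{2}\leq X\,[\,e_{i}^{2}/|1-r^{2}|\,]$ for $i=1,3$.
Using $hX\leq9/8$ and the definition \eqref{eq:W}, we arrive at
$$\tfrac{3}{10}hm_{1}^{2}+\tfrac{5}{108}h\delta^{2}\leq[w]-[W].$$
Inserting this into \eqref{eq:sum} and using $\Lambda\leq k^{2}$ finishes the proof.
\end{proof}

\subsection{Translations}
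\label{ssec:transl}

\begin{lem}[Control of the translations]
\label{lem:transl}
If $m_{2}\leq0.36$, then $m_{2}^{2}\leq\frac{40}{41}[W]$.
\end{lem}

\begin{proof}
There is $\tQ\in\bbS_{0}$ with $|\tQ|^{2}=3/2$ such that $m_{2}=\av{f\varphi}$ for $\varphi(\vo):=\vo\cdot\tQ\vo$.
We have $|\varphi|\leq1$ and $\int_{B}f\varphi=0$.
Put $s:=\frac{5}{4}m_{2}\leq0.45$ and $\alpha:=s\varphi(\vo)$. Then
\begin{equation}
\label{eq:bathtub}
2\theta sm_{2}-[W]\leq\frac{1}{|B|}\int_{r>1}(2\theta\alpha f-W)_{+}\,d\vx
+\frac{1}{|B|}\int_{r<1}(-2\theta\alpha f-W)_{+}\,d\vx.
\end{equation}
Since $W\geq0$, only $\alpha>0$ contributes to the first integral, and only $\alpha<0$ to the second.
Since $2|\alpha|r\leq0.9r$ and $g\leq1$, Lemma \ref{lem:W} yields
$$(2\theta|\alpha|f-W)_{+}\leq\theta\big(2|\alpha|r-|1-r^{2}|\big)_{+}.$$
We integrate along rays. The right hand side of \eqref{eq:bathtub} is then at most $\theta$ times
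the mean of $\Psi(\alpha)$ over the unit sphere, where, for either sign of $\alpha$,
\begin{align*}
\Psi(\alpha)&:=\int_{1}^{\alpha+\sqrt{1+\alpha^{2}}}(1+2\alpha r-r^{2})\,3r^{2}\,dr\\
&\phantom{:}=\tfrac{2}{5}\sqrt{1+\alpha^{2}}\,\big(1+7\alpha^{2}+6\alpha^{4}\big)-\tfrac{2}{5}+4\alpha^{3}+\tfrac{12}{5}\alpha^{5}.
\end{align*}
With $\sqrt{1+\alpha^{2}}\leq1+\alpha^{2}/2$ and $|\alpha|\leq0.45$ we get
$$\Psi(\alpha)\leq3\alpha^{2}+4\alpha^{3}+(3.8+2.4\alpha+1.2\alpha^{2})\alpha^{4}
\leq3\alpha^{2}+4\alpha^{3}+5.2\,\alpha^{4}.$$
By Lemma \ref{lem:formulas} (v) the spherical mean of $\Psi(s\varphi)$ is at most
$$s^{2}\big(\tfrac{3}{5}+\tfrac{8}{35}s+5.2\cdot\tfrac{3}{35}s^{2}\big)\leq\tfrac{4}{5}s^{2}.$$
Hence $[W]\geq\theta\big(2sm_{2}-\frac{4}{5}s^{2}\big)=\frac{5}{4}\theta m_{2}^{2}=\frac{41}{40}m_{2}^{2}$.
\end{proof}

\begin{theo}[Torsional bound]
\label{theo:torsion}
We have $\Lambda_{\infty}(\Om)\leq k^{2}\,(1-10^{-4}\cA^{2})$.
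\end{theo}

\begin{proof}
If $\cA=0$, this follows from Theorem \ref{theo:ball}.
If $\Lambda_{\infty}(\Om)<25/4$, it follows from $\cA\leq2$ and $k^{2}>6.253$.
In the remaining case let $\Lambda:=\min\{\Lambda_{\infty}(\Om),k^{2}\}$.
By Lemma \ref{lem:apriori} we have $m_{2}\leq0.36$ and $\av{f^{2}}\leq\av{r^{2}}\leq0.96$.
Lemmas \ref{lem:rot} and \ref{lem:transl}, followed by Lemma \ref{lem:W} and Lemma \ref{lem:compare} (iii), give
$$k^{2}-\Lambda\geq\frac{k^{2}}{41}\,[W]\geq\frac{k^{2}\cA^{2}}{41\cdot120}>0.$$
So $\Lambda=\Lambda_{\infty}(\Om)$, and the assertion follows.
\end{proof}

\subsection{Radial Fields}
\label{ssec:radial}

For the radial mode, Weinberger's argument \cite{W} applies once the profile is continued in the right way.

\begin{theo}[Radial bound]
\label{theo:radial}
Let $-2/3<\lambda\leq0$. There is $c>0$, depending only on $\lambda$, such that
$\Lambda_{\lambda}(\Om)\leq z_{0}\,(1-c\,\cA^{2})$.
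\end{theo}

\begin{proof}
Let $\gamma:=4\eta-2\in[0,1)$ and
$$\vv:=a(r)\,\vo,\qquad
a(r):=\begin{cases}j_{1}(\sqrt{\eta z_{0}}\,r)/j_{1}(\sqrt{\eta z_{0}}),&r\leq1,\\ r^{\gamma},&r\geq1.\end{cases}$$
On $B$ this is the eigenfield for $z_{0}$.
On $(0,1]$ the quotient $ra'/a=1-b_{1}(\eta z_{0}r^{2})$ decreases from $1$ to $\gamma$.
So $\vv$ is of class $C^{1}$, $a$ is non-decreasing, and $a/r$ is decreasing on $(0,\infty)$.

We place the origin at a minimum point of the coercive function
$\bs{y}\mapsto\int_{\Om}\int_{0}^{|\vx-\bs{y}|}a(t)\,dt\,d\vx$. Then $\av{\vv}=0$.
As $\vv$ is pointwise orthogonal to the rotations about the origin, $\vv\in\RM^{\bot}$.
The energy density of $\vv$ is
$$e:=2|\symna\vv|^{2}+\lambda(\div\vv)^{2}
=\frac{1}{\eta}\Big(a'-\gamma\frac{a}{r}\Big)^{2}+4(3-4\eta)\frac{a^{2}}{r^{2}}.$$
It is bounded on $\R^{3}$ by some $C_{0}=C_{0}(\lambda)$, and its first term vanishes for $r\geq1$.

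Let $G:=e-z_{0}a^{2}$. Then $\int_{B}G=0$, and $G\leq G(1)$ for $r\geq1$.
For $r<1$ we have $-(a/r)'\geq\eta z_{0}r/5$, because $a/r\geq1$ and $b_{1}(y)\geq y/5$.
Hence $G-G(1)\geq C_{1}(1-r)$ on $(0,1)$ with $C_{1}=C_{1}(\lambda)>0$.
Lemma \ref{lem:compare} gives $\av{G}\leq-C_{1}\cA^{2}/24$, and therefore
$$\Lambda_{\lambda}(\Om)\leq\frac{\av{e}}{\av{a^{2}}}
=\frac{z_{0}\av{e}}{\av{e}-\av{G}}\leq\frac{z_{0}C_{0}}{C_{0}+C_{1}\cA^{2}/24}.$$
Since $\cA\leq2$, this is the assertion.
\end{proof}

\subsection{The Isoperimetric Inequality}
\label{ssec:mainres}

We now drop the normalisations of $\mu$ and $|\Om|$.

\begin{theo}[Szeg\H{o}--Weinberger inequality for elastic bodies]
\label{theo:main}
Let $\Om\subset\R^{3}$ be a bounded strong Lipschitz domain, and let $\Om^{*}$ be a ball of radius $R$ with $|\Om^{*}|=|\Om|$.
Let $\mu>0$ and $-2\mu/3<\lambda\leq\infty$. Then
$$\Lambda_{\lambda,\mu}(\Om)\leq\big(1-c\,\cA(\Om)^{2}\big)\,\Lambda_{\lambda,\mu}(\Om^{*}),$$
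where $c>0$ depends only on $\lambda/\mu$.
In particular, \eqref{eq:main} holds, with equality if and only if $\Om$ is a ball.
For $0\leq\lambda\leq\infty$ we have $\Lambda_{\lambda,\mu}(\Om^{*})=\mu k^{2}/R^{2}$, and one may take $c=10^{-4}$.
\end{theo}

\begin{proof}
By scaling let $\mu=R=1$.
If $\Lambda_{\lambda}(B)=k^{2}$, we use $\Lambda_{\lambda}(\Om)\leq\Lambda_{\infty}(\Om)$ and Theorem \ref{theo:torsion}.
Otherwise Theorem \ref{theo:ball} shows that $\lambda<0$ and $\Lambda_{\lambda}(B)=z_{0}$,
and Theorem \ref{theo:radial} applies.
\end{proof}

The case $\lambda=0$ is a statement about the elasticity complex.

\begin{cor}[Optimal constant of the elasticity complex]
\label{cor:c2}
The best constant in \eqref{eq:c2} satisfies
$$c_{2}(\Om)\geq\frac{\sqrt{2}}{k}\Big(\frac{3|\Om|}{4\pi}\Big)^{1/3},$$
with equality if and only if $\Om$ is a ball.
\end{cor}

\begin{rem}[Scope]
The following comments concern the hypotheses.
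\begin{itemize}
\item[\bf(i)]
All trial fields are restrictions of $C^{1}$ fields on $\R^{3}$.
So the estimate in Theorem \ref{theo:main} holds for every bounded open set,
if the minimum in \eqref{eq:Lambda} is replaced by an infimum.
\item[\bf(ii)]
Theorem \ref{theo:torsion} uses solenoidal fields only.
Hence the bound $\mu k^{2}/R^{2}$ also holds for every inhomogeneous and anisotropic body of unit density
whose elasticity tensor $\mathbb{C}$ satisfies $\mathbb{C}(\vx)\tS:\tS\leq2\mu|\tS|^{2}$ for all $\tS\in\bbS_{0}$.
\item[\bf(iii)]
The constant $10^{-4}$ has not been optimised.
We make no claim about other space dimensions, or about the constants $c_{0}$ and $c_{1}$ of the complex.
\end{itemize}
\end{rem}

\appendix

\section{Some Formulas}
\label{app:formulas}

For a unit vector $\vo$ we define linear operators on $\bbS_{0}$ by
$$\cJ(\vo)\tS:=(\spn\vo)\tS-\tS\spn\vo,\qquad
\cL(\vo)\tS:=2\sym\big((\vo\times\tS\vo)\otimes\vo\big),\qquad
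\cK:=\tfrac{1}{2}(5\cL-\cJ).$$
For such operators the colon denotes the Hilbert--Schmidt product, e.g.,
$\cJ:\cK=\sum_{j}\cJ\tS_{j}:\cK\tS_{j}$.

\begin{lem}
\label{lem:formulas}
Let $\vo,\vo'$ be unit vectors and $t:=\vo\cdot\vo'$. Then the following identities hold.
\begin{itemize}
\item[\bf(i)]
$\sum_{j}(\vo\times\tS_{j}\vo)\cdot(\vo'\times\tS_{j}\vo')=P_{2}(t)$.
\item[\bf(ii)]
$\sum_{j}\big(\vo\times(\vo\times\tS_{j}\vo)\big)\cdot\big(\vo'\times(\vo'\times\tS_{j}\vo')\big)
=t^{3}=\frac{3}{5}P_{1}(t)+\frac{2}{5}P_{3}(t)$.
\item[\bf(iii)]
$\cJ(\vo):\cJ(\vo')=10t$,\quad $\cK(\vo):\cJ(\vo')=0$,\quad $\cK(\vo):\cK(\vo')=10P_{3}(t)$.
\item[\bf(iv)]
For $\vu=f(r)\,\vo\times\tS\vo$ with $\tS\in\bbS_{0}$ and $g=f/r$ we have $\div\vu=0$ and
$$\symna\vu=\frac{f'+3g}{10}\,\cJ\tS+\frac{f'-2g}{5}\,\cK\tS,\qquad
\sym(\vu\otimes\vx)=\frac{rf}{10}\,\cJ\tS+\frac{rf}{5}\,\cK\tS.$$
\item[\bf(v)]
For $\tQ\in\bbS_{0}$ with $|\tQ|^{2}=3/2$ and $\varphi=\vo\cdot\tQ\vo$,
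the spherical means of $\varphi^{2}$ and $\varphi^{4}$ are $1/5$ and $3/35$.
The spherical mean of $\varphi^{3}$ is at most $2/35$.
\end{itemize}
\end{lem}

\begin{proof}
Since $(\tS_{j})$ is an orthonormal basis of $\bbS_{0}$,
$$\sum_{j}(\bs{a}\cdot\tS_{j}\bs{b})(\bs{c}\cdot\tS_{j}\bs{d})
=\tfrac{1}{2}(\bs{a}\cdot\bs{c})(\bs{b}\cdot\bs{d})
+\tfrac{1}{2}(\bs{a}\cdot\bs{d})(\bs{b}\cdot\bs{c})
-\tfrac{1}{3}(\bs{a}\cdot\bs{b})(\bs{c}\cdot\bs{d}).$$
In particular, $\sum_{j}\tS_{j}\vo\cdot\tS_{j}\vo'=5t/3$.
By Lagrange's identity the sum in (i) equals $\frac{5}{3}t^{2}-(\frac{1}{2}+\frac{1}{6}t^{2})=P_{2}(t)$.
With $\vo\times(\vo\times\tS\vo)=(\vo\cdot\tS\vo)\vo-\tS\vo$,
the sum in (ii) equals $t(t^{2}-\frac{1}{3})-\frac{4}{3}t+\frac{5}{3}t=t^{3}$.

For (iii) let $\bs{n}:=\vo'\times\vo$. By (i),
$$\cL(\vo):\cL(\vo')=2tP_{2}(t)-2\sum_{j}(\bs{n}\cdot\tS_{j}\vo)(\bs{n}\cdot\tS_{j}\vo')
=2tP_{2}(t)-t(1-t^{2})=4t^{3}-2t.$$
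The products $\cJ(\vo):\cJ(\vo')$ and $\cL(\vo):\cJ(\vo')$ are linear in $\vo'$
and invariant under rotations about $\vo$.
So they equal $t$ times their values at $\vo'=\vo$.
The first of these values is $10$, since the skew-symmetric operator $\cJ(\vo)$
generates the rotations about $\vo$ and has the eigenvalues $0,\pm i,\pm2i$.
The second is $2$, by $(\cJ(\vo)\tS)\vo=\vo\times\tS\vo$ and (i).
Now (iii) follows from the definition of $\cK$.

For (iv) write $\vu=(f/r^{2})\,\vx\times\tS\vx$.
The Jacobian of $\vx\times\tS\vx$ is $(\spn\vx)\tS-\spn(\tS\vx)$, with symmetric part $\frac{r}{2}\cJ\tS$. Hence
$$\symna\vu=\tfrac{1}{2}g\,\cJ\tS+\tfrac{1}{2}(f'-2g)\,\cL\tS,\qquad
\sym(\vu\otimes\vx)=\tfrac{1}{2}rf\,\cL\tS.$$
Insert $\cL=(\cJ+2\cK)/5$. Taking the trace gives $\div\vu=0$.

Finally, for trace-free $\tQ$ the spherical means of $\varphi^{2}$, $\varphi^{3}$, $\varphi^{4}$ are
$$\frac{2\tr\tQ^{2}}{15},\qquad\frac{8\tr\tQ^{3}}{105},\qquad\frac{12(\tr\tQ^{2})^{2}+48\tr\tQ^{4}}{945}.$$
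On $\bbS_{0}$ we have $\tr\tQ^{4}=|\tQ|^{4}/2$ and $|\tr\tQ^{3}|\leq|\tQ|^{3}/\sqrt{6}$. This gives (v).
\end{proof}

\end{document}
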